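\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title[The sharp H\"older exponent for the CCF equation]{The sharp H\"older exponent at the singular time\\ for the C\'ordoba--C\'ordoba--Fontelos equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

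\begin{abstract}
We determine the H\"older regularity, up to blow-up, of the solution of $\theta_t-u\theta_x=0$, $u=H\theta$, with datum $(1+x^2)^{-1}$. There is a constant $\gamma\in[8/15,5/9]$, given by a min--max formula, such that the solution stays bounded in $C^\gamma$, every higher H\"older seminorm diverges at an exact power rate, and a cusp $|x|^\gamma$ forms. The blow-up is asymptotically self-similar. The exponent and the profile are the same for every smooth positive superposition of Poisson kernels and for all nearby even data, including compactly supported ones. The proof rests on a contraction property of the rescaled nonlinear flow in a weighted $L^2$ distance, which requires no smallness.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the singularities of the C\'ordoba--C\'ordoba--Fontelos equation
\begin{equation}\label{eq:CCF}\tag{CCF}
\theta_t-u\theta_x=0,\qquad u=H\theta,\qquad \theta(0,\cdot)=\theta_0,
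\end{equation}
on the real line, where $H$ is the Hilbert transform and $\theta_0\in H^\infty:=\bigcap_jH^j(\R)$. The model goes back to Baker, Li and Morlet~\cite{BLM}. Its smooth solutions can break down in finite time, as C\'ordoba, C\'ordoba and Fontelos showed in~\cite{CCF}; other proofs are given in~\cite{Kiselev,SV}. These arguments do not describe the singularity. Silvestre and Vicol~\cite{SV} conjectured that vanishing viscosity limits obey a $C^{1/2}$ bound.

Castro, Enciso and Fern\'andez~\cite{CEF} recently followed the solution with datum $(1+x^2)^{-1}$ over its whole lifespan. They proved that it is bounded in $C^{2/5}$ and that its $C^{2/3}$ seminorm diverges. They asked whether this gap can be narrowed, possibly with computer assistance, and predicted a threshold above $1/2$. They also raised the problem of treating compactly supported truncations of the datum.

We close the gap, endpoint included, and we do so for an open set of data that contains these truncations. Let $\cS$ be the set of functions in $H^\infty$ of the form
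\begin{equation}\label{eq:S}
\theta_0(x)=\int_{(0,\infty)}\frac{a^2}{a^2+x^2}\dd\mu(a),
\end{equation}
where $\mu$ is a nonzero finite positive measure.

\begin{theorem}\label{thm:intro}
There exist a constant $\gamma$ with
\[
\frac8{15}\le\gamma\le\frac59
\]
and a set $\cU\supset\cS$, open for the $H^3$ norm in the space of even $H^\infty$ functions, with the following property. For every $\theta_0\in\cU$, the maximal smooth solution of \eqref{eq:CCF} has a finite lifespan $T$, and:
\begin{itemize}
\item[(i)] $\displaystyle\sup_{0\le t<T}\big(\norm{\theta(t,\cdot)}_{C^\gamma}+\norm{u(t,\cdot)}_{C^\gamma}\big)<\infty$.
\item[(ii)] For every $\gamma<\beta<1$,
\[
[\theta(t,\cdot)]_{C^\beta}\asymp[u(t,\cdot)]_{C^\beta}\asymp(T-t)^{-\frac{\beta-\gamma}{1-\gamma}},\qquad
\norm{\theta_x(t,\cdot)}_{L^\infty}\asymp\norm{u_x(t,\cdot)}_{L^\infty}\asymp\frac1{T-t}.
\]
\item[(iii)] As $t\uparrow T$, $\theta(t,\cdot)$ converges uniformly to a function $\theta_T$, and for some $c>0$
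\[
\theta_T(x)=\theta_0(0)-(c+o(1))|x|^\gamma\qquad\text{as }x\to0.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The datum of~\cite{CEF} corresponds to $\mu=\delta_1$. If $\chi\in C_c^\infty(\R)$ is even and equals $1$ near the origin, then $\chi(x/R)(1+x^2)^{-1}$ tends to this datum in $H^3$ as $R\to\infty$. It therefore belongs to $\cU$ for large $R$. Since $\gamma>1/2$, all the solutions in the theorem remain bounded in $C^{1/2}$.
\end{remark}

The exponent is characterized exactly in Proposition~\ref{prop:minmax}. Theorem~\ref{thm:main} adds convergence, with a rate, to a self-similar profile that does not depend on the datum.

\subsection{Sketch of the proof}
From~\cite{CEF} we take the fact that the evolution preserves the representation \eqref{eq:S}. We rescale the deficit $\theta_0(0)-\theta$ to a function $Q(\tau,y)=y^2f(\tau,y)$ with $f(\tau,0)=1$. The scales are chosen so that $f$ solves a quadratic equation with no modulation parameters:
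\begin{equation}\label{eq:f}
f_\tau+yf_y+Hf\,(y^2f)_y=0.
\end{equation}
For data in $\cS$, the function $f$ is an average of the kernels $a^2/(a^2+y^2)$. The main new observation is that any two such solutions satisfy
\begin{equation}\label{eq:contraction}
\Big\|\frac{f_1(\tau)-f_2(\tau)}y\Big\|_{L^2}\le e^{-\tau/2}\Big\|\frac{f_1(0)-f_2(0)}y\Big\|_{L^2}.
\end{equation}
Indeed, the difference solves the linearization of \eqref{eq:f} at $(f_1+f_2)/2$. The associated quadratic form is affine in this midpoint, so it suffices to estimate it for one kernel. There the nonlocal term has rank two, and the transport term dominates it.

The contraction produces a profile that attracts all of $\cS$. A sliding argument gives a min--max formula for its growth exponent $\gamma$, and one explicit trial function gives the bounds $8/15$ and $5/9$. We then upgrade the convergence to a norm that controls the gradient. This step needs no representation of the solution, which is why $\cU$ is open. The H\"older estimates follow by integrating along particle trajectories.

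\subsection{Related results and further questions}
The derivative $\theta_x$ solves the generalized Constantin--Lax--Majda equation with parameter $-1$. For this parameter, self-similar blow-up from nonsmooth data was studied in~\cite{EJ,EGM}. Huang, Qin, Wang and Wei~\cite{HQWW} constructed a smooth self-similar solution, with length scale $(T-t)^{c_l}$ and $1<c_l<3$. Huang and Li~\cite{HL} proved that it is stable up to finite codimension, and deduced that some $C_c^\infty$ datum blows up in an asymptotically self-similar way. Their data are selected near the profile by a shooting argument. Theorem~\ref{thm:intro} concerns prescribed data, which may be arbitrarily far from the profile.

Our length scale has $c_l=1/(1-\gamma)\in[15/7,9/4]$. This agrees with the value $c_l\approx2.18$, that is $\gamma\approx0.541$, computed for the stable profile in~\cite{EF,Discovery}.

Dynamic rescaling with singularly weighted $L^2$ norms is a standard tool for local stability in this family~\cite{CHH,EGM}. The splitting into damping and compact terms in Section~\ref{sec:stability} is also standard, and is used in~\cite{HL}. Our min--max formula is modelled on the Collatz--Wielandt formula and its analogue for front speeds~\cite{HR}.

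We have no closed form for $\gamma$. We also make no claim about data outside $\cU$, and hence none about the conjecture of~\cite{SV} for general data. The unstable profiles computed in~\cite{EF,Discovery} indicate that some even data produce other exponents.

\subsection{Organization of the paper}
Section~\ref{sec:rescaling} introduces the rescaled variables and bounds the moments of the representing measure. The contraction is proved in Section~\ref{sec:contraction}, and the exponent is studied in Section~\ref{sec:exponent}. Section~\ref{sec:stability} constructs $\cU$, and Section~\ref{sec:proof} returns to the original variables. Appendix~\ref{app:trial} contains the computation for the trial function. No step uses computer-assisted estimates.

\subsection{Notation}
We use $H\phi(x)=\frac1\pi\pv\int_\R\frac{\phi(z)}{x-z}\dd z$. For even $\phi$ this reads
\begin{equation}\label{eq:Heven}
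H\phi(x)=\frac{2x}\pi\pv\int_0^\infty\frac{\phi(z)}{x^2-z^2}\dd z,
\end{equation}
an expression that vanishes on constants. The H\"older seminorm on $\R$ is $[\,\cdot\,]_{C^\beta}$, and $\norm\cdot_{C^\beta}=\norm\cdot_{L^\infty}+[\,\cdot\,]_{C^\beta}$. We write $A\asymp B$ if $A/B$ lies between positive constants independent of time, and $A\sim B$ if $A/B\to1$. Integrals in $a$ are over $(0,\infty)$, and other unmarked integrals are over $\R$. For $a>0$, let
\[
p_a(y)=\frac{a^2}{a^2+y^2},\qquad q_a=1-p_a,\qquad h_a(y)=Hp_a(y)=\frac{ay}{a^2+y^2}.
\]
Then $\widehat p_a(\xi)=\pi ae^{-a|\xi|}$, and
\begin{equation}\label{eq:kernel}
|\partial^jp_a(y)|\le C_j(a+|y|)^{-j}p_a(y),\qquad|\partial^jh_a(y)|\le C_ja^{-j}.
\end{equation}

\section{Rescaled variables and the measure representation}\label{sec:rescaling}

We recall the standard local theory; see \cite{Dong} and \cite[Appendix A]{CEF}. Each $\theta_0\in H^\infty$ generates a unique maximal solution, which lies in $C([0,T);H^j)$ for all $j$ and is even if $\theta_0$ is. Moreover:
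\begin{itemize}
\item[(L1)] If $T<\infty$, then $\int_0^T(\norm{\theta_x}_{L^\infty}+\norm{u_x}_{L^\infty})\dd t=\infty$.
\item[(L2)] If $t_0<T$ and $\theta_0^n\in H^\infty$ tends to $\theta_0$ in $H^3$, then $\theta^n$ exists on $[0,t_0]$ for large $n$ and tends to $\theta$ in $C([0,t_0];H^3)$.
\end{itemize}
For (L2), note that $d=\theta^n-\theta$ solves $d_t=(u+Hd)d_x+\theta_xHd$, so that $\frac{\mathrm d}{\mathrm dt}\norm d_{H^3}\le C(\norm\theta_{H^4}+\norm d_{H^3})\norm d_{H^3}$.

\begin{proposition}[Castro--Enciso--Fern\'andez]\label{prop:CEF}
If $\theta_0\in\cS$, then $\theta(t,\cdot)\in\cS$ for all $t<T$.
\end{proposition}

\begin{proof}
Proposition 3.1 of~\cite{CEF} states that if $\theta_0\in H^\infty$ is represented by a probability measure with $\int(a+a^{-1})\dd\mu<\infty$, then so is $\theta(t,\cdot)$ for $t<(\int a^{-1}\dd\mu)^{-1}=1/u_x(0,0)$. Since $u_x(t,0)$ is locally bounded on $[0,T)$, iteration reaches every $t<T$. The symmetry $\theta\mapsto c\,\theta(ct,x)$ removes the normalization of the mass.

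For general $\mu$, restrict it to $[1/n,n]$. The resulting data increase to $\theta_0$, and their Fourier transforms are positive and increase to $\widehat\theta_0$. They therefore converge in $H^3$. Their measures at time $t$ have mass at most $\theta_0(0)$, so a subsequence converges weakly on $[0,\infty]$ to some $\mu_t$. By (L2), $\theta(t,x)=\int p_a(x)\dd\mu_t+\mu_t(\{\infty\})$ for $x\ne0$. The last term vanishes because $\theta$ decays, and the identity extends to $x=0$ by continuity.
\end{proof}

Let $\cE$ be the set of even $\theta_0\in H^\infty$ with $\theta_0''(0)<0$. It contains $\cS$. For $\theta_0\in\cE$ we have $u(t,0)=0$ and $\theta(t,0)=\theta_0(0)$. Put
\[
m(t)=u_x(t,0),\qquad J(t)=-\tfrac12\theta_{xx}(t,0).
\]
Differentiating the equation twice at the origin gives $J'=2mJ$, so $J>0$. We define a length $\ell>0$, an amplitude $A$ and a new time $\tau$ on $[0,T)$ by
\[
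\Big(\frac1\ell\Big)'=\frac m\ell+J,\quad\ell(0)=1,\qquad A=J\ell^2,\qquad\tau(t)=\int_0^t\frac A\ell\dd t'.
\]
The rescaled unknowns are
\[
Q(\tau,y)=\frac{\theta_0(0)-\theta(t,\ell y)}A,\qquad U(\tau,y)=\frac{u(t,\ell y)}A,\qquad f=\frac Q{y^2},\qquad\Omega=Q_y,\qquad k(\tau)=U_y(\tau,0).
\]
The function $f$ is smooth and even, $f(\tau,0)=1$, and $U_y=-H\Omega$. With a dot denoting $\mathrm d/\mathrm d\tau$, the definitions give
\begin{equation}\label{eq:scales}
\dot\ell=-(1+k)\ell,\qquad\dot A=-2A,
\end{equation}
and \eqref{eq:CCF} becomes
\begin{equation}\label{eq:Q}
Q_\tau+VQ_y=2Q,\qquad V:=(1+k)y-U.
\end{equation}
Inserting $\frac{z^2}{y^2-z^2}=\frac{y^2}{y^2-z^2}-1$ in \eqref{eq:Heven}, we obtain
\begin{equation}\label{eq:W}
k=\frac1\pi\int f\dd y,\qquad U=y(k-W),\qquad V=y(1+W),\qquad\text{where }W:=yHf.
\end{equation}
Hence \eqref{eq:Q} is equivalent to \eqref{eq:f}.

\begin{lemma}\label{lem:global}
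Let $\theta_0\in\cE$. If $\norm\Omega_{L^\infty}+\norm{U_y}_{L^\infty}$ is bounded over the lifespan, then $\tau\to\infty$ as $t\uparrow T$.
\end{lemma}

\begin{proof}
Suppose $\tau$ is bounded. Since $k$ is bounded, so is $\mathrm dt/\mathrm d\tau=\ell/A$, and $T<\infty$. The integral in (L1) equals $\int(\norm\Omega_{L^\infty}+\norm{U_y}_{L^\infty})\dd\tau$, which is finite. This is a contradiction.
\end{proof}

Let $\cM$ be the convex set of functions $f=\int p_a\dd\nu$, where $\nu$ is a probability measure with $\int(a+a^{-j})\dd\nu<\infty$ for all $j\ge0$. For $f\in\cM$ we define $Q=y^2f$, $\Omega=Q'$, and $k,W,U,V$ by \eqref{eq:W}. Explicitly,
\begin{equation}\label{eq:rep}
k=\int a\dd\nu,\qquad W=\int aq_a\dd\nu,\qquad U=\int ayp_a\dd\nu,\qquad\Omega=\int2yp_a^2\dd\nu.
\end{equation}
Since $yq_a'=2p_aq_a$, it follows that
\begin{equation}\label{eq:basic}
0\le yW'\le2W\le2k,\qquad|yf'|\le2f,\qquad|\Omega|\le k,\qquad|U'|\le k.
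\end{equation}

\begin{lemma}\label{lem:moments}
Let $\theta_0\in\cS$. Then $\tau$ ranges over $[0,\infty)$, $f(\tau,\cdot)\in\cM$, and its measure $\nu_\tau$ satisfies
\[
\sup_{\tau\ge0}\int(a+a^{-j})\dd\nu_\tau<\infty\qquad\text{for every }j\ge0.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:CEF}, $f=J^{-1}\int p_{a/\ell}\,a^{-2}\dd\mu_t(a)$. Thus $f=\int p_a\dd\nu_\tau$, where $\nu_\tau$ has mass $f(\tau,0)=1$ and first moment $\frac1\pi\int f=k$. Set $n_j=\int a^{-j}\dd\nu_\tau$. We have
\[
p_a=\sum_{i<j}(-y^2/a^2)^i+(-y^2/a^2)^jp_a.
\]
By induction and monotone convergence as $y\to0$, the number $(-1)^jn_{2j}$ is the Taylor coefficient of $y^{2j}$ in $f$. It is therefore finite, and $f\in\cM$.

The coefficient of $y^{2j+1}$ in $Hf$ is $(-1)^jn_{2j+1}$. Comparing coefficients in \eqref{eq:f} and using H\"older's inequality gives, for $j\ge1$,
\[
\dot n_{2j}+2j\,n_{2j}=\sum_{i+l=j-1}(2l+2)\,n_{2i+1}n_{2l}\le j(j+1)\,n_{2j}^{1-\frac1{2j}}.
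\]
So $n_{2j}$ is bounded in time.

Next we integrate \eqref{eq:f} over $\R$. By \eqref{eq:basic} and the boundedness of $Q$, all terms are $O((1+y^2)^{-1})$, locally uniformly in $\tau$. Plancherel's identity gives $\int h_aq_b'=\int h_a'p_b=\pi ab/(a+b)^2$. After symmetrizing in $a$ and $b$,
\[
\dot k=k-\iint ab\,\frac{a^2+b^2}{2(a+b)^2}\dd\nu_\tau(a)\dd\nu_\tau(b)\le k-\frac{k^2}4.
\]
This is the Riccati bound of~\cite{CEF} in our variables. Hence $k$ is bounded, and Lemma~\ref{lem:global} applies by \eqref{eq:basic}.
\end{proof}

\section{A kernel inequality and the contraction estimate}\label{sec:contraction}

The linearization of \eqref{eq:f} at $f$ is $g_\tau+\cL_fg=0$, where
\[
\cL_fg:=yg'+Hf\,(y^2g)'+Hg\,(y^2f)'=(1+W)yg'+2Wg+\Omega\,Hg.
\]

\begin{lemma}\label{lem:key}
Let $f\in\cM$. Let $g\in L^2$ be smooth and even, with $g(0)=0$ and with $g$ and $yg'$ bounded. Then
\[
\int(\cL_fg)\,\frac g{y^2}\dd y\ge\frac12\int\frac{g^2}{y^2}\dd y.
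\]
\end{lemma}

\begin{proof}
The function $G=g/y$ is odd and lies in $L^1\cap L^2$, so $Hg=yHG-\frac1\pi\int G=yHG$. Integrating by parts and using $yW'\le2W$, we find
\begin{align*}
\int(\cL_fg)\frac g{y^2}&=\int\Big(\frac12+\frac52W-\frac12yW'\Big)G^2+\int\Omega\,G\,HG\\
&\ge\frac12\int G^2+\frac32\int WG^2+\int\Omega\,G\,HG.
\end{align*}
It is therefore enough to show that, for every odd $G\in L^2$,
\begin{equation}\label{eq:key}
\Big|\int\Omega\,G\,HG\Big|\le\sqrt{\frac32}\int WG^2.
\end{equation}
By \eqref{eq:rep} and Fubini's theorem we may take $\nu=\delta_a$, and by scaling $a=1$. Write $p=p_1$ and $q=q_1=y^2p$, so that $\Omega=2yp^2$ and $W=q$. The antisymmetry of $H$ gives
\[
\int\Omega\,G\,HG=\frac1{2\pi}\iint\frac{\Omega(y)-\Omega(z)}{y-z}\,G(y)G(z)\dd y\dd z.
\]
Only the part of the kernel that is odd in $z$ contributes. This part is
\[
\frac{z\Omega(y)-y\Omega(z)}{y^2-z^2}=2yz\,\frac{p(y)^2-p(z)^2}{y^2-z^2}=-2yz\,p(y)p(z)\big(p(y)+p(z)\big).
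\]
Consequently,
\[
\int\Omega\,G\,HG=-\frac2\pi\Big(\int ypG\Big)\Big(\int yp^2G\Big).
\]
Now $|y|p=\sqrt{pq}$, $\int p=\pi$ and $\int p^3=3\pi/8$. By Cauchy--Schwarz, the right side is at most $\frac2\pi\sqrt\pi\sqrt{3\pi/8}\int qG^2$ in absolute value. This is \eqref{eq:key}.
\end{proof}

\begin{proposition}\label{prop:profile}
Equation \eqref{eq:f} has exactly one stationary solution $f_*$ in $\cM$. For every $\theta_0\in\cS$,
\[
\norm{(f(\tau,\cdot)-f_*)/y}_{L^2}\le Ce^{-\tau/2},
\]
and $f\to f_*$, $Hf\to Hf_*$ in $C^j_{\rm loc}(\R)$ for every $j$.
\end{proposition}

\begin{proof}
Let $f_1,f_2$ be smooth solutions of \eqref{eq:f} with values in $\cM$ and with bounded first moments. Because the nonlinearity is quadratic, $g=f_1-f_2$ solves $g_\tau+\cL_{\bar f}\,g=0$ with $\bar f=(f_1+f_2)/2\in\cM$. The functions $g$ and $g_\tau$ are even, vanish at the origin, and are bounded by \eqref{eq:basic}. We may thus differentiate $\int g^2/y^2$ under the integral sign, and Lemma~\ref{lem:key} yields \eqref{eq:contraction}.

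Fix $\theta_0\in\cS$, and apply \eqref{eq:contraction} to $f$ and its time translates. This gives
\[
\norm{(f(\tau+s)-f(\tau))/y}_{L^2}\le Ce^{-\tau/2},\qquad0\le s\le1.
\]
Hence $(f(\tau)-1)/y$ converges in $L^2$ as $\tau\to\infty$.

By Lemma~\ref{lem:moments}, the measures $\nu_\tau$ are tight on $(0,\infty)$. Let $\nu_*$ be a weak limit along a sequence $\tau_n\to\infty$. It obeys the same moment bounds, so $f_*=\int p_a\dd\nu_*\in\cM$. By \eqref{eq:kernel} and the bounds on the negative moments, $f\to f_*$ and $Hf\to Hf_*$ in every $C^j_{\rm loc}$ along this sequence. The $L^2$ convergence shows that $f_*$ does not depend on the sequence, so these limits hold as $\tau\to\infty$.

Integrating \eqref{eq:f} over $[\tau,\tau+1]$ and letting $\tau\to\infty$ shows that $f_*$ is stationary. Its uniqueness and the rate of convergence follow from \eqref{eq:contraction}.
\end{proof}

\section{A min--max formula for the exponent}\label{sec:exponent}

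Quantities associated with $f_*$ carry a star. The stationary equation is
\begin{equation}\label{eq:profile}
(1+W_*)\,yQ_*'=2Q_*.
\end{equation}
Since $W_*\to k_*$ at infinity, we define
\[
\gamma:=\frac2{1+k_*}.
\]

For $f\in\cM$ and $y>0$, set
\[
S_f=\frac{2Q}{yQ'}-1,\qquad w_f=\frac Wk,\qquad\cR_f=\frac{S_f}{w_f}.
\]
These functions do not change if $f$ is multiplied by a positive constant. Replacing $f$ by $f(\lambda\,\cdot)$ composes them with the same dilation. We have $S_f=-y^2f'/Q'>0$ and $S_f(0+)=0$. The function $w_f$ increases from $0$ to $1$, while $w_f/y^2$ is bounded and decreasing. Equation \eqref{eq:profile} says that $S_*=W_*=k_*w_*$.

\begin{lemma}\label{lem:compare}
Let $f_1,f_2\in\cM$.
\begin{itemize}
\item[(a)] If $S_{f_1}\ge S_{f_2}$ on $(0,\infty)$, then $w_{f_1}\ge w_{f_2}$ on $(0,\infty)$.
\item[(b)] If $0<c<1$, then $w_{f_1}(\lambda\,\cdot)\ge c\,w_{f_2}$ on $(0,\infty)$ for all large $\lambda$.
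\end{itemize}
\end{lemma}

\begin{proof}
(a) The hypothesis says that $Q_1/Q_2=f_1/f_2$ is nonincreasing. Fix $y>0$ and multiply $f_2$ by a constant so that $f_1(y)=f_2(y)$. Put $s=w_{f_2}(y)\in(0,1)$, so that $W_2(y)=sk_2$. By \eqref{eq:Heven} and \eqref{eq:W},
\[
W_1(y)-sk_1=\frac2\pi\int_0^\infty\Big(\frac{y^2}{y^2-z^2}-s\Big)\big(f_1(z)-f_2(z)\big)\dd z.
\]
Both factors are nonnegative for $z<y$ and nonpositive for $z>y$. Hence $w_{f_1}(y)\ge s$.

(b) Choose $y_0$ with $w_{f_1}(y_0)=c$. Then $w_{f_1}(\lambda y)\ge c\min\{1,(\lambda y/y_0)^2\}$, whereas $w_{f_2}(y)\le\min\{1,Cy^2\}$.
\end{proof}

\begin{proposition}\label{prop:minmax}
The exponent $\gamma$ satisfies
\[
\frac2\gamma-1=k_*=\max_{f\in\cM}\,\inf_{y>0}\cR_f(y)=\min_{f\in\cM}\,\sup_{y>0}\cR_f(y).
\]
Moreover $13/5\le k_*\le11/4$, that is, $8/15\le\gamma\le5/9$.
\end{proposition}

\begin{proof}
Since $\cR_{f_*}\equiv k_*$, the formula follows once we show that $\inf\cR_f\le k_*\le\sup\cR_f$ for all $f\in\cM$.

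Suppose that $\kappa:=\sup\cR_f<k_*$, and let $\eta=(\kappa/k_*)^{1/2}<1$. For large $\lambda$, Lemma~\ref{lem:compare}(b) gives $S_*(\lambda\,\cdot)\ge\kappa w_f\ge S_f$. Whenever $S_*(\lambda\,\cdot)\ge S_f$, part (a) and the monotonicity of $w_*/y^2$ give
\[
S_*(\eta\lambda y)\ge\eta^2k_*w_*(\lambda y)\ge\kappa w_f(y)\ge S_f(y).
\]
Iterating, we find $S_f(y)\le S_*(\eta^n\lambda y)\to0$. This contradicts $S_f>0$.

Suppose instead that $\kappa:=\inf\cR_f>k_*$, so that $\eta=(\kappa/k_*)^{1/2}>1$. For small $\lambda$, part (b) gives $S_*(\lambda\,\cdot)\le\kappa w_f\le S_f$. The displayed inequalities now all hold in reverse. Thus $S_f(y)\ge S_*(\eta^n\lambda y)\to k_*$ for every $y>0$, which contradicts $S_f(0+)=0$.

The numerical bounds follow by taking for $f$ the function of Lemma~\ref{lem:trial}.
\end{proof}

The lower bound on $k_*$ controls the solution at large $y$.

\begin{lemma}\label{lem:tail}
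Let $\theta_0\in\cS$. For all $j\ge0$, $\tau\ge0$ and $y\in\R$,
\begin{equation}\label{eq:tail}
|\partial_y^jQ|+|\partial_y^jU|\le C_j(1+|y|)^{2/3-j}.
\end{equation}
The same bounds hold for $Q_*$ and $U_*$. Moreover $U_*'=-H\Omega_*$ in $L^4$, and $Q_*(y)\sim c_*y^\gamma$ as $y\to\infty$ for some $c_*>0$.
\end{lemma}

\begin{proof}
As $k_*>7/3$, there is $R$ with $W_*(R)>7/3$. By Proposition~\ref{prop:profile} and the monotonicity of $W$, there is $\tau_0$ such that $W\ge7/3$ for $y\ge R$ and $\tau\ge\tau_0$. In this region, along the characteristics $\dot y=V$,
\[
\frac{\mathrm d}{\mathrm d\tau}\log(y^{-3/5}Q)=2-\frac35(1+W)\le0.
\]
Backward characteristics leave the region through $y=R$, where $Q\le R^2$, or through $\tau=\tau_0$. For $\tau\le\tau_0$ we have $Q\le\theta_0(0)/A\le C$. Hence $Q\le Cy^{3/5}$ for all $y\ge R$ and $\tau\ge0$.

It follows that $\nu_\tau([y,\infty))\le2f(\tau,y)\le Cy^{-7/5}$ for $y\ge R$. So $\int a^{4/3}\dd\nu_\tau$ is bounded in time, and $\int a^{4/3}\dd\nu_*<\infty$. For $|y|\ge1$, \eqref{eq:tail} now follows from \eqref{eq:kernel} and \eqref{eq:rep}: use $p_a\le(a/|y|)^{4/3}$ for $Q$ and $p_a\le(a/|y|)^{1/3}$ for $U$. For $|y|\le1$ it follows from Lemma~\ref{lem:moments}. The same argument applies to $\nu_*$.

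The identity $U'=-H\Omega$ holds for each kernel, and it can be integrated against $\nu_*$ in $L^4$ because $\norm{yp_a^2}_{L^4}=Ca^{5/4}$. Finally, \eqref{eq:profile} gives
\[
\frac{yQ_*'}{Q_*}=\frac2{1+k_*-U_*/y}=\gamma+O(y^{-1/3}),
\]
so $\log(y^{-\gamma}Q_*)$ has a finite limit.
\end{proof}

\section{Convergence of the gradient and stability}\label{sec:stability}

In this section $\theta_0\in\cE$ is arbitrary. Let $Y$ be the space of odd $v\in L^4$ with $v''\in L^2$ and $v'(0)=0$, with norm
\[
\norm v_Y^2=\norm v_{L^4}^2+\norm{v''}_{L^2}^2.
\]
Splitting into low and high frequencies shows that
\begin{equation}\label{eq:embed}
\norm v_{W^{1,4}}+\norm v_{W^{1,\infty}}+\norm{Hv}_{W^{1,4}}+\norm{Hv}_{W^{1,\infty}}\le C\norm v_Y.
\end{equation}
To $v\in Y$ we associate
\[
G(y)=\frac1{y^3}\int_0^yv=\frac12\int_0^1(1-s)^2v''(sy)\dd s,\qquad Z(y)=\int_0^y\big(Hv(z)-Hv(0)\big)\dd z.
\]
Minkowski's inequality gives $\norm G_{L^2}\le C\norm v_Y$. By Lemma~\ref{lem:tail}, $v=\Omega-\Omega_*$ belongs to $Y$. For this choice, $G=(f-f_*)/y$ and $Z=V-V_*$.

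\begin{proposition}\label{prop:stability}
There is $\varepsilon_0>0$ with the following property. Let $\theta_0\in\cE$, and suppose that $\norm{\Omega-\Omega_*}_Y<\varepsilon_0$ at some time. Then $\tau$ ranges over $[0,\infty)$, and $\norm{\Omega(\tau,\cdot)-\Omega_*}_Y\le Ce^{-\tau/4}$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{The weighted norm.} The difference $g=f-f_*$ solves $g_\tau+\cL_{f_*}g+v\,Hg=0$. It satisfies the hypotheses of Lemma~\ref{lem:key}, because $Q$ and $\Omega$ are bounded, locally uniformly in time. Since $Hg=yHG$,
\begin{equation}\label{eq:low}
\frac12\frac{\mathrm d}{\mathrm d\tau}\norm G_{L^2}^2\le\Big(-\frac12+\norm v_{L^\infty}\Big)\norm G_{L^2}^2.
\end{equation}

\textbf{Step 2.} \emph{The norm of $Y$.} Differentiating \eqref{eq:Q} gives $v_\tau=2v-(Vv)'-(Z\Omega_*)'$. Therefore
\begin{align*}
\frac14\frac{\mathrm d}{\mathrm d\tau}\int v^4&=\int\Big(2-\frac34V'\Big)v^4-\int(Z\Omega_*)'v^3,\\
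\frac12\frac{\mathrm d}{\mathrm d\tau}\int(v'')^2&=\int\Big(2-\frac52V'\Big)(v'')^2-\int\big(3V''v'+V'''v+(Z\Omega_*)'''\big)v''.
\end{align*}
The integrations by parts are justified with a cutoff, since $V$ is globally Lipschitz.

In the first identity we write $V'=1+k_*-U_*'+Z'$ and use $2-\frac34(1+k_*)<-\frac12$. In the second we write $V=V_*+Z$ and use $V_*'=1+W_*+yW_*'\ge1$. By \eqref{eq:embed},
\[
\norm{Z'}_{L^\infty}\le C\norm v_Y,\qquad\norm{Z''v'}_{L^2}+\norm{Z'''v}_{L^2}\le C\norm v_Y^2.
\]
The top-order part of $(Z\Omega_*)'''$ is $\Omega_*Hv''$, and $\int\Omega_*v''Hv''=\frac12\int v''\,[\Omega_*,H]v''$. Altogether,
\begin{equation}\label{eq:high}
\frac12\frac{\mathrm d}{\mathrm d\tau}\norm v_Y^2\le-\frac12\norm v_Y^2+N(v)\norm v_Y+C\norm v_Y^3,
\end{equation}
where
\begin{align*}
N(v)={}&\norm{U_*'v}_{L^4}+\norm{(Z\Omega_*)'}_{L^4}+\norm{3U_*''v'+U_*'''v}_{L^2}\\
&+\norm{Z\Omega_*'''+3Z'\Omega_*''+3Z''\Omega_*'}_{L^2}+\norm{[\Omega_*,H]v''}_{L^2}.
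\end{align*}

\textbf{Step 3.} \emph{Compactness.} By Lemma~\ref{lem:tail},
\begin{equation}\label{eq:coeff}
U_*',\ \Omega_*,\ y\Omega_*'\in L^4,\qquad U_*'',\ U_*''',\ \Omega_*',\ \Omega_*'',\ y\Omega_*'''\in L^2.
\end{equation}
In particular $N(v)\le C\norm v_Y$. We claim that, for some $C_0>0$,
\begin{equation}\label{eq:compact}
N(v)\le\tfrac1{16}\norm v_Y+C_0\norm G_{L^2}\qquad\text{for all }v\in Y.
\end{equation}
Otherwise there are $v_n$ with $\norm{v_n}_Y=1$, $N(v_n)\ge1/16$ and $G_n\to0$ in $L^2$. Then $v_n=(y^3G_n)'\to0$ in distributions, so $v_n\rightharpoonup0$ in $L^4$ and $v_n''\rightharpoonup0$ in $L^2$. The same holds for $Hv_n$.

By \eqref{eq:embed} and the compact embedding $H^2_{\rm loc}\subset C^1_{\rm loc}$, the functions $v_n$, $v_n'$, $Z_n/y$, $Z_n'$, $Z_n''$ are uniformly bounded and tend to zero pointwise. By \eqref{eq:coeff} and dominated convergence, the first four terms of $N(v_n)$ tend to zero. So does the last, because $[\Omega_*,H]$ is compact on $L^2$. Indeed, $\Omega_*$ is a uniform limit of functions $b\in C_c^\infty$, and each $[b,H]$ is Hilbert--Schmidt. This contradiction proves \eqref{eq:compact}.

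\textbf{Step 4.} \emph{Conclusion.} Let $E=\norm v_Y^2+32C_0^2\norm G_{L^2}^2$, which is comparable to $\norm v_Y^2$. By \eqref{eq:compact}, $N(v)\norm v_Y\le\frac18\norm v_Y^2+4C_0^2\norm G_{L^2}^2$. Adding \eqref{eq:high} and $32C_0^2$ times \eqref{eq:low} gives
\[
\dot E\le-\tfrac34E+CE^{3/2},
\]
with a constant independent of the datum. If $\varepsilon_0$ is small, then $\dot E\le-E/2$ from the given time on. By \eqref{eq:embed}, both $\Omega$ and $U_y=U_*'-Hv$ remain bounded, and Lemma~\ref{lem:global} applies.
\end{proof}

Let $\cU$ be the set of $\theta_0\in\cE$ for which $\norm{\Omega-\Omega_*}_Y<\varepsilon_0$ at some time $t_0<T$.

\begin{corollary}\label{cor:open}
The set $\cU$ contains $\cS$, and it is open for the $H^3$ norm in the space of even $H^\infty$ functions.
\end{corollary}

\begin{proof}
If $\theta_0\in\cS$, then $\norm{\Omega-\Omega_*}_Y\to0$ by Proposition~\ref{prop:profile}, \eqref{eq:tail} and dominated convergence.

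The quantities $m$ and $J$ are continuous functionals on $H^3$. Thus $\cE$ is open and, by (L2), $\ell(t_0)$ and $A(t_0)$ depend continuously on the datum. The function $\Omega=-(\ell/A)\,\theta_x(t_0,\ell\,\cdot)$ then depends continuously on the datum in $H^2$, whose norm dominates that of $Y$.
\end{proof}

\section{Proof of the main theorem: self-similar asymptotics and H\"older estimates}\label{sec:proof}

We deduce Theorem~\ref{thm:intro} from the following quantitative statement.

\begin{theorem}\label{thm:main}
Let $\theta_0\in\cU$. Then $T<\infty$, and the following hold.
\begin{itemize}
\item[(a)] There are $c_1,c_2>0$ such that $\ell(t)\sim c_1(T-t)^{1/(1-\gamma)}$ and $A(t)\sim c_2\,\ell(t)^\gamma$ as $t\uparrow T$.
\item[(b)] For all $t<T$ and $y\in\R$,
\[
\Big|(T-t)\theta_x(t,\ell y)+\frac{\Omega_*(y)}{k_*-1}\Big|+\Big|(T-t)u_x(t,\ell y)-\frac{U_*'(y)}{k_*-1}\Big|\le C(T-t)^{1/7}.
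\]
In particular, $(T-t)u_x(t,0)\to(2-\gamma)/(2-2\gamma)$.
\item[(c)] For all $t<T$ and $x\in\R$, we have $|\theta_x(t,x)|\le C\big(1+(|x|+\ell(t))^{\gamma-1}\big)$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} -- (a) and (b)]
Proposition~\ref{prop:stability} and \eqref{eq:embed} give
\begin{equation}\label{eq:uniform}
\norm{\Omega-\Omega_*}_{L^\infty}+\norm{U_y-U_*'}_{L^\infty}\le Ce^{-\tau/4}.
\end{equation}
In particular $k=k_*+O(e^{-\tau/4})$. By \eqref{eq:scales}, for some $c>0$,
\[
\ell=c\,e^{-(1+k_*)\tau}\big(1+O(e^{-\tau/4})\big),\qquad A=J(0)e^{-2\tau}.
\]
Since $k_*>1$, the function $\mathrm dt/\mathrm d\tau=\ell/A$ is integrable. Hence $T<\infty$ and
\[
T-t=\frac{\ell}{(k_*-1)A}\big(1+O(e^{-\tau/4})\big).
\]
Part (a) follows from $\gamma=2/(1+k_*)$ and $(k_*+1)/(k_*-1)=1/(1-\gamma)$.

For (b), we have $\theta_x(t,\ell y)=-(A/\ell)\Omega$ and $u_x(t,\ell y)=(A/\ell)U_y$. Also $e^{-\tau/4}\asymp(T-t)^{1/(4k_*-4)}$, and $4k_*-4\le7$. So (b) follows from \eqref{eq:uniform}.
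\end{proof}

Since $V_*(y)\ge y$ for $y>0$, \eqref{eq:uniform} lets us fix $t_0<T$ such that $V\ge y/2$ for $y>0$ and $t\ge t_0$. A \emph{trajectory} is a positive solution of $X'=-u(t,X)$. Its rescaled position $y=X/\ell$ solves $\dot y=V$, so it increases after $t_0$.

\begin{lemma}\label{lem:traj}
Let $X$ be a trajectory with $X(t_1)\ge R\,\ell(t_1)$, where $t_1\ge t_0$ and $R\ge1$. Then, for $t_1\le t<T$,
\[
\Big|\log\frac{X(t)}{X(t_1)}\Big|\le C\big(R^{-1/3}+e^{-\tau(t_1)/4}\big),\qquad|\theta_x(t,X(t))|\le C|\theta_x(t_1,X(t_1))|.
\]
\end{lemma}

\begin{proof}
Write $\tau_1=\tau(t_1)$. Then $y(\tau)\ge Re^{(\tau-\tau_1)/2}$. By \eqref{eq:uniform} and Lemma~\ref{lem:tail}, $|U_y|+|U|/y\le C(y^{-1/3}+e^{-\tau/4})$. Along the trajectory, therefore,
\[
\int_{t_1}^T\Big(|u_x|+\frac{|u|}X\Big)\dd t=\int_{\tau_1}^\infty\Big(|U_y|+\frac{|U|}y\Big)\dd\tau\le C\big(R^{-1/3}+e^{-\tau_1/4}\big).
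\]
It remains to integrate $(\log X)'=-u/X$ and $\frac{\mathrm d}{\mathrm dt}\theta_x(t,X)=u_x\theta_x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} -- (c)]
We may assume $t>t_0$ and $x\ge0$. By (a) and \eqref{eq:uniform}, $\norm{\theta_x}_{L^\infty}\le CA/\ell\le C\ell^{\gamma-1}$. This covers the case $x\le\ell(t)$.

If $x>\ell(t)$, consider the trajectory with $X(t)=x$. If $X(t_0)\ge\ell(t_0)$, Lemma~\ref{lem:traj} gives $|\theta_x(t,x)|\le C$. Otherwise $X(t_1)=\ell(t_1)$ for some $t_1\in(t_0,t)$. The lemma then gives $x\asymp\ell(t_1)$ and $|\theta_x(t,x)|\le C\ell(t_1)^{\gamma-1}\le Cx^{\gamma-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro} -- (i) and (ii)]
The assertions about $\gamma$ and $\cU$ are Proposition~\ref{prop:minmax} and Corollary~\ref{cor:open}.

Let $\gamma\le\beta<1$. By Theorem~\ref{thm:main}(c), $|\theta_x|\le C(1+\ell^{\gamma-\beta}|x|^{\beta-1})$. Since $\ell$ is bounded and $\norm\theta_{L^\infty}$ is conserved, integration gives $[\theta]_{C^\beta}\le C\ell^{\gamma-\beta}$. Conversely, comparing the points $0$ and $\ell$ gives $[\theta]_{C^\beta}\ge A\ell^{-\beta}Q(\tau,1)$, and $Q(\tau,1)\to Q_*(1)>0$. On compact time intervals the seminorm is continuous and positive. Finally, $H$ is bounded for the $C^\beta$ seminorm by Privalov's theorem, and $\theta=-Hu$. Thus
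\[
[u]_{C^\beta}\asymp[\theta]_{C^\beta}\asymp\ell^{\gamma-\beta}\asymp(T-t)^{-\frac{\beta-\gamma}{1-\gamma}}.
\]
Together with Theorem~\ref{thm:main}(b), this proves (ii).

The case $\beta=\gamma$ bounds the seminorms in (i), and it gives $|u|\le C|x|^\gamma$. It remains to bound $\norm u_{L^\infty}$. Splitting the integral at $|x|=1$ and using Theorem~\ref{thm:main}(c),
\[
\frac{\mathrm d}{\mathrm dt}\norm\theta_{L^2}^2=2\int u\theta\theta_x\dd x\le C+C\norm\theta_{L^2}^2.
\]
So $\norm u_{L^2}=\norm\theta_{L^2}$ is bounded on $[0,T)$, and hence so is $\norm u_{L^\infty}\le C(\norm u_{L^2}+[u]_{C^\gamma})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro} -- (iii)]
As $\gamma>1/2$, the derivative $|\theta_t|=|u\theta_x|\le C\min\{1,|x|^\gamma\}(1+|x|^{\gamma-1})$ is bounded. Hence $\theta(t,\cdot)$ has a uniform limit $\theta_T$.

Fix $R\ge1$. Let $x>0$ be small, and let $t>t_0$ be so close to $T$ that $x>R\ell(t)$. The trajectory with $X(t)=x$ satisfies $X(t_0)<R\ell(t_0)$, since otherwise Lemma~\ref{lem:traj} would bound $x$ from below. So $X(t_1)=R\ell(t_1)$ for some $t_1\in(t_0,t)$. By the same lemma, $x\asymp R\ell(t_1)$. In particular $t_1\to T$ as $x\to0$, uniformly in $t$. Since $\theta$ is constant along $X$,
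\[
\frac{\theta_0(0)-\theta(t,x)}{x^\gamma}=\frac{A(t_1)}{\ell(t_1)^\gamma}\cdot\frac{Q(\tau(t_1),R)}{R^\gamma}\cdot\Big(\frac{X(t_1)}{X(t)}\Big)^\gamma.
\]
Let $t\uparrow T$ and then $x\downarrow0$. The upper and lower limits of $x^{-\gamma}(\theta_0(0)-\theta_T(x))$ both lie between the two numbers $c_2R^{-\gamma}Q_*(R)\exp(\pm CR^{-1/3})$. By Lemma~\ref{lem:tail}, these tend to $c_2c_*>0$ as $R\to\infty$. Since $\theta_T$ is even, (iii) follows.
\end{proof}

\appendix
\section{An explicit trial function}\label{app:trial}

\begin{lemma}\label{lem:trial}
There is $f\in\cM$ with $13/5\le\cR_f\le11/4$ on $(0,\infty)$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{The function.} Let $\beta=5/9$ and
\[
Q=\frac{(1+iy)^\beta+(1-iy)^\beta}2-1,\qquad U=\frac{(1+iy)^\beta-(1-iy)^\beta}{2i}.
\]
The classical formula $z^\beta=\frac{\sin\pi\beta}\pi\int_0^\infty\frac z{z+s}s^{\beta-1}\dd s$ gives, for real $y$,
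\[
Q+iU=\frac{\sin\pi\beta}\pi\int_1^\infty(q_a+ih_a)\frac{(a-1)^\beta}a\dd a.
\]
Since $q_a=y^2p_a/a^2$ and $\beta<1$, the function $Q/y^2$ is a positive multiple of some $f\in\cM$, and $w_f=1-U/(\beta y)$. The binomial series gives
\[
S_f=\frac{(2-\beta)(3-\beta)}{12}y^2+O(y^4),\qquad w_f=\frac{(1-\beta)(2-\beta)}6y^2+O(y^4).
\]
Thus $\cR_f(0+)=\frac{3-\beta}{2(1-\beta)}=\frac{11}4$. We must determine, for $\kappa=13/5$ and $\kappa=11/4$, the sign of
\[
D:=yQ'(S_f-\kappa w_f)=2Q-(1+\kappa)yQ'+\frac\kappa\beta UQ'.
\]

\textbf{Step 2.} \emph{An integral formula.} As a function of $r=y^2$, $D$ is holomorphic on $\mathbb C\setminus(-\infty,-1]$. It is $O(|r|^{\beta/2})$ at infinity, $O(|r+1|^{\beta-1})$ at $-1$, and $O(r^2)$ at $0$. Cauchy's formula yields
\begin{equation}\label{eq:cauchy}
\frac{D(r)}r=\int_1^\infty\frac{\rho(s)}{1+r/s}\dd s,\qquad\rho(s)=\frac{\operatorname{Im}D(-s+i0)}{\pi s^2},\qquad\int_1^\infty\rho\dd s=0.
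\end{equation}
When $\kappa=11/4$ we have $D=O(r^3)$, so also $\int_1^\infty\rho(s)s^{-1}\dd s=0$.

At $r=-a^2+i0$ with $a>1$, the two powers take the values $B_1=e^{i\pi\beta}(a-1)^\beta$ and $B_2=(a+1)^\beta$. There
\[
yQ'=\frac{\beta a}2\Big(\frac{B_1}{a-1}+\frac{B_2}{a+1}\Big),\qquad UQ'=-\frac\beta4(B_1-B_2)\Big(\frac{B_1}{a-1}+\frac{B_2}{a+1}\Big).
\]
With $z=a-1$, we obtain $\operatorname{Im}D=\frac12\sin(\pi\beta)\,z^{\beta-1}\phi(z)$, where
\[
\phi(z)=\kappa\psi(z)+2z-(1+\kappa)\beta(z+1),\qquad\psi(z)=c\,z^{5/9}+(z+2)^{-4/9},
\]
and $c=-\cos\pi\beta=\sin(\pi/18)\in(0.17,0.175)$. So $\rho(s)$ has the sign of $\phi(\sqrt s-1)$.

\textbf{Step 3.} \emph{The lower bound.} For $\kappa=13/5$ we have $\phi=\kappa\psi-2$. The inequality $\psi'>0$ is equivalent to $z^{4/9}(z+2)^{-13/9}<5c/4$. The left side is largest at $z=8/9$, where it equals
\[
\frac9{26}\Big(\frac4{13}\Big)^{4/9}<\frac9{26}\cdot\frac35<0.21<\frac{5c}4.
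\]
Here we used $(4/13)^4<0.009<(3/5)^9$. Thus $\phi$ is strictly increasing. As $\rho$ has integral zero, it changes sign exactly once, from negative to positive, at some $s_1$. For $r>0$, \eqref{eq:cauchy} gives
\[
\frac{D(r)}r=\int_1^\infty\rho(s)\Big(\frac1{1+r/s}-\frac1{1+r/s_1}\Big)\dd s>0.
\]
Hence $\cR_f>13/5$.

\textbf{Step 4.} \emph{The upper bound.} For $\kappa=11/4$ we have $\phi'=\kappa(\psi'-\frac1{33})$. At a zero of $\psi''$, we have $(z+2)^{-13/9}=\frac{5c}{13}(z+2)z^{-13/9}$, and therefore
\[
\psi'(z)=\frac{5c}{117}(9z-8)z^{-13/9}\le\frac{45c}{169}\Big(\frac9{26}\Big)^{4/9}<\frac{45}{169}\cdot0.175\cdot0.63<\frac1{33}.
\]
The first inequality comes from maximizing at $z=26/9$, and the second uses $(9/26)^4<0.015<0.63^9$. So every critical value of $\psi'$ is below $1/33$, while $\psi'(0+)=\infty$ and $\psi'(\infty)=0$. It follows that $\psi'$ takes the value $1/33$ exactly once. Thus $\phi$ first increases and then decreases.

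Being orthogonal to $1$ and $1/s$, the function $\rho$ changes sign at least twice. Its signs are therefore $-,+,-$, with changes at some $s_1<s_2$. For $r>0$, the kernel $(1+r/s)^{-1}$ is a strictly convex function of $1/s$. Subtract from it the affine function of $1/s$ that agrees with it at $s_1$ and $s_2$. This leaves the integral in \eqref{eq:cauchy} unchanged, and the new kernel has signs $+,-,+$. Hence $D(r)<0$, that is, $\cR_f<11/4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLM} G.~R. Baker, X.~Li and A.~C. Morlet, Analytic structure of two 1D-transport equations with nonlocal fluxes, \emph{Physica D} 91 (1996), 349--375.

\bibitem{CEF} \'A.~Castro, A.~Enciso and A.~J. Fern\'andez, H\"older estimates up to the singular time for the C\'ordoba--C\'ordoba--Fontelos equation, arXiv preprint, September 2026.

\bibitem{CHH} J.~Chen, T.~Y. Hou and D.~Huang, On the finite time blowup of the De Gregorio model for the 3D Euler equations, \emph{Comm. Pure Appl. Math.} 74 (2021), 1282--1350.

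\bibitem{CCF} A.~C\'ordoba, D.~C\'ordoba and M.~A. Fontelos, Formation of singularities for a transport equation with nonlocal velocity, \emph{Ann. of Math.} 162 (2005), 1377--1389.

\bibitem{Dong} H.~Dong, Well-posedness for a transport equation with nonlocal velocity, \emph{J. Funct. Anal.} 255 (2008), 3070--3097.

\bibitem{EF} J.~Eggers and M.~A. Fontelos, Selection of singular solutions in non-local transport equations, \emph{Nonlinearity} 33 (2020), 325--340.

\bibitem{EGM} T.~M. Elgindi, T.-E. Ghoul and N.~Masmoudi, Stable self-similar blow-up for a family of nonlocal transport equations, \emph{Anal. PDE} 14 (2021), 891--908.

\bibitem{EJ} T.~M. Elgindi and I.-J. Jeong, On the effects of advection and vortex stretching, \emph{Arch. Ration. Mech. Anal.} 235 (2020), 1763--1817.

\bibitem{HR} K.~P. Hadeler and F.~Rothe, Travelling fronts in nonlinear diffusion equations, \emph{J. Math. Biol.} 2 (1975), 251--263.

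\bibitem{HL} D.~Huang and X.~Li, Asymptotically self-similar finite-time blowups of the generalized Constantin--Lax--Majda model and the 1D Hou--Luo model, arXiv:2611.37084.

\bibitem{HQWW} D.~Huang, X.~Qin, X.~Wang and D.~Wei, Self-similar finite-time blowups with smooth profiles of the generalized Constantin--Lax--Majda model, \emph{Arch. Ration. Mech. Anal.} 248 (2024); arXiv:2305.05895.

\bibitem{Kiselev} A.~Kiselev, Regularity and blow up for active scalars, \emph{Math. Model. Nat. Phenom.} 5 (2010), 225--255.

\bibitem{SV} L.~Silvestre and V.~Vicol, On a transport equation with nonlocal drift, \emph{Trans. Amer. Math. Soc.} 368 (2016), 6159--6188.

\bibitem{Discovery} Y.~Wang et al., Discovery of unstable singularities, arXiv:2509.14185.

\end{thebibliography}

\end{document}
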